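# Iterated topological Hochschild homology detects entire lines of the Adams–Novikov spectral sequence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zha proved that $(T^n\otimes\mathbb F_p)^{hT^n}$ has chromatic height $n-1$, and then computed the corresponding height for every connective $\mathbb E_\infty$-ring. We prove a stronger kind of statement. For $p\ge n+2$, the unit of $(T^n\otimes\mathbb F_p)^{hT^n}$ detects every element of the stable stems of Adams–Novikov filtration at most $n-1$. At every prime, it detects all filtrations up to $n-O(\log n)$. The version with coefficients in generalized Moore spectra contains the height lower bound at all odd primes as its filtration-zero case. As applications, $K(K(\mathbb Z))$ detects all divided $\beta$-elements in homotopy for $p\ge5$, and $K(K(K(\mathbb Z)))$ detects the $\gamma$-family for $p\ge7$.

## 1. Introduction

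Fix a prime $p$. For an $\mathbb E_\infty$-ring $R$, put
$$X_n(R)=(T^n\otimes R)^{hT^n},\qquad X_0(R)=R,$$
where $T^n\otimes R$ is $n$-fold iterated topological Hochschild homology. The trace gives a ring map $K^{(n)}(R)\to X_n(R)$ from iterated algebraic $K$-theory.

### Previous results

Veen [Ve] showed that $v_{n-1}$ is nonzero in $k(n-1)_*X_n(\mathbb F_p)$ for $p\ge5$ and $n\le p$. Fang [Fa] proved an analogue for the connective image-of-$J$ spectrum $j_p$.

Zha [Z1] proved that $X_n(\mathbb F_p)$, $X_n(\mathbb Z)$ and $X_n(j_p)$ have heights $n-1$, $n$ and $n+1$. In [Z2], Zha determined the height of $X_n(R)$ for every $p$-local connective $\mathbb E_\infty$-ring, and also treated $\mathrm{BP}\langle m\rangle$. This settles the height question for connective $\mathbb E_\infty$-rings.

Height does not determine which elements of $\pi_*\mathbb S$ a ring *detects*, that is, which have nonzero image under its unit. For example, Morava $E$-theory detects none in positive degrees.

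Angelini-Knoll [AK] conjectured that if $R$ detects the $n$-th Greek letter family, then $K(R)$ detects the next one. Let $\mathbb F$ be a finite field whose order generates $(\mathbb Z/p^2)^\times$. Using $X_1(j_p)$, he proved for $p\ge5$ that $K(K(\mathbb F)^\wedge_p)$ and $K(K(\mathbb Z))$ detect $\beta_k$ when $p\nmid k$. He asked about the entire divided $\beta$-family. This is the strongest earlier result of this kind that I know.

### New results

Spheres, Moore spectra and $\mathrm{MU}$ are $p$-local throughout. Let $v_i\in \mathrm{MU}_*$ be the coefficient of $x^{p^i}$ in the $p$-series, so $v_0=p$.

A *generalized Moore spectrum of type $r$* is obtained from $\mathbb S$ by successively coning off $r$ self-maps which induce powers of $v_0,\dots,v_{r-1}$ on $\mathrm{MU}$-homology. For $r=0$ it is $\mathbb S$.

**Theorem A.** *Let $R$ be a connective $\mathbb E_\infty$-ring in which $p$ is not invertible, and let $V$ be a generalized Moore spectrum of type $r$. Suppose that $n\ge1$ and $\ell\ge0$ satisfy*
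$$(p-1)^2p^{\,n-2}>(\ell+1)(p^{\,r+\ell}-1).\tag{1}$$
*Then every element in the kernel of $\pi_*V\to\pi_*(V\otimes X_n(R))$ has Adams–Novikov filtration greater than $\ell$.*

There is no restriction on the stem. Since $(p-1)^2>p(p-2)$ and $(p-1)^2\ge 1$, inequality (1) holds in both of the following cases:

* $n\ge r+\ell+1$ and $\ell\le p-3$;
* $n\ge r+\ell+2+\log_p(\ell+1)$, for any prime $p$.

In particular, every nonzero element of $\pi_*\mathbb S$ is detected in $X_n(R)$ for all large $n$.

**Corollary B.** *Assume (1). The conclusion of Theorem A also holds with $X_n(R)$ replaced by $K^{(n)}(R)$, $X_{n-1}(\mathbb Z)$ or $K^{(n-1)}(\mathbb Z)$. If $p$ is odd and $n\ge2$, it holds for $X_{n-2}(j_p)$ and $K^{(n-1)}(\mathbb F)$ as well.*

**Corollary C.** *Let $1\le\ell\le p-3$. Every element of $\pi_*\mathbb S$ of Adams–Novikov filtration at most $\ell$ is detected in each of*
$$X_{\ell+1}(\mathbb F_p),\quad X_\ell(\mathbb Z),\quad X_{\ell-1}(j_p),\quad K^{(\ell)}(\mathbb Z),\quad K^{(\ell)}(\mathbb F).$$
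*For $\ell=2$ and $p\ge5$, this includes every $\beta_k$ and every divided $\beta$-element that survives to homotopy. For $\ell=3$ and $p\ge7$, it includes every $\gamma_k$.*

**Relation to the height theorems.** Let $p$ be odd, $\ell=0$ and $r=n-1$. By [HSm], we can choose $V$ with a self-map $v$ inducing a power of $v_r$. The iterates of $v$ on the bottom cell have filtration zero, so Theorem A gives $V[v^{-1}]\otimes X_n(\mathbb F_p)\ne0$. For a ring, this is equivalent to $K(n-1)$-nonacyclicity [LMMT, Lemma 2.3]. Thus, at odd primes, the case $\ell=0$ of Theorem A and Corollary B gives the lower bounds in all three main theorems of [Z1].

**Sharpness and limits.** Because $X_n(\mathbb F_p)$ has height $n-1$, it detects only finitely many members of a family obtained by iterating a $v_n$-self-map. So the bound $n\ge r+\ell+1$ is optimal for $R=\mathbb F_p$ when $\ell=0$, and also for the $\alpha$-, $\beta$- and $\gamma$-families.

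I do not prove that this bound suffices when $\ell>p-3$. Nor do I prove Angelini-Knoll's conjecture for arbitrary rings, or recover the results of [Z2] for general rings of positive height.

### Method and credits

The proof has three steps.

1. We construct an $\mathbb E_\infty$-map from $\mathbb F_p$ to a completed $n$-fold Tate construction of an approximation $e$ to the sphere (§§3–4).
2. After taking torus fixed points, we show that replacing $e$ by the sphere loses nothing in filtration at most $\ell$ (§5).
3. We split the $p$-complete sphere off its completed $n$-fold Tate construction, compatibly with the Adams–Novikov filtration (§6).

The use of the residual circle action on a Tate construction to prove redshift is due to Yuan [Yu]. The prototypes for step 1 are the descriptions of $\mathrm{THH}(\mathbb F_p)$ in [NS] and of $\mathrm{THH}(\mathbb Z)$ in [DR]. Lemma 3.1 was inspired by Burklund's use of nilpotence to construct multiplicative structures [Bu]. Step 3 is a filtered form of a consequence of the Segal conjecture [Lin, AGM]. We prove it directly, using Lubin's construction of quotient group laws [Lu].

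## 2. Preliminaries

In §§2–6 all spectra are $p$-local. Rings and ring maps of spectra are $\mathbb E_\infty$. We identify an abelian group with its Eilenberg–Mac Lane spectrum.

### Filtered spectra

A filtered spectrum is a tower $\cdots\to A^{w+1}\to A^w\to\cdots$ indexed by $\mathbb Z$. We call $w$ the weight, write $u$ for the structure map, and use Day convolution. The unit $\mathbf 1$ is $\mathbb S$ in weights $w\le0$ and zero otherwise.

On filtered spectra concentrated in weights $\le 0$, setting all terms of weight $\le-m$ to zero is a symmetric monoidal localization. Consequently:

**(U)** The quotient $\mathbf 1/u^m$ is initial among filtered rings concentrated in weights $-m<w\le0$.

For a filtered ring $A$, the quotient $A/u^m=A\otimes\mathbf 1/u^m$ is a filtered ring with terms $A^w/A^{w+m}$. We also write $u^a\in\pi_0A^{-a}$ for the image of $1$. Multiplication by this class is the $a$-fold structure map.

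Let $L_k$ be left Kan extension along $w\mapsto kw$. It is symmetric monoidal, it preserves the term of weight zero, and $L_k(\mathbf 1/u^m)=\mathbf 1/u^{km}$.

### The even filtration

For a cosimplicial spectrum $P^\bullet$ whose homotopy groups are even, put
$$\mathrm{fil}^wP=\operatorname{Tot}\tau_{\ge2w}P^\bullet.$$
This is a complete, exhaustive filtration of $\operatorname{Tot}P^\bullet$, with $\pi_{2w-i}\mathrm{gr}^wP=H^i(\pi_{2w}P^\bullet)$.

Write $E^{[q]}=E^{\otimes(q+1)}$ for a ring $E$, and put $\Gamma^q=\pi_*\mathrm{MU}^{[q]}$. For $P^\bullet=V\otimes \mathrm{MU}^{[\bullet]}$ we denote the filtration by $\mathrm{fil}^*V$; compare [HRW]. We use these standard facts.

* An element of $\pi_*V$ has Adams–Novikov filtration $>\ell$ if and only if it vanishes in $\operatorname{Tot}_\ell(V\otimes \mathrm{MU}^{[\bullet]})$.
* We have $\mathrm{fil}^0V=V$ and $\mathrm{gr}^0\mathbb S=\mathbb Z_{(p)}$.
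* The spectrum $\mathrm{gr}^w\mathbb S$ is $w$-connective, and it vanishes unless $p-1$ divides $w$.

### Iterated Tate constructions

Give a spectrum $M$ the trivial $T$-action. Then $M^{tC_p}$ has a residual action of $T/C_p\cong T$. Iterating $n$ times gives an exact, lax symmetric monoidal functor
$$\Phi(M)=(\cdots(M^{tC_p})\cdots)^{tC_p}$$
to spectra with $T^n$-action. There is a natural multiplicative map $M\to\Phi(M)$. For $M$ bounded below, put
$$\widehat\Phi(M)=\lim_k\Phi(\tau_{\le k}M),\qquad Z(M)=\widehat\Phi(M)^{hT^n}.$$

In this definition we may use any tower of bounded-above spectra $M_k$ under $M$ for which the connectivity of $M\to M_k$ tends to infinity, since such a tower is pro-equivalent to the Postnikov tower. It follows that $\widehat\Phi$ and $Z$ are exact.

For a graded abelian group $N$, write $N((t))$ for the graded iterated Laurent series group $N((t_1))\cdots((t_n))$, with $|t_i|=-2$. This is an exact functor of $N$. Put
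$$D=\mathbb Z_{(p)}((t))^\wedge_p,\qquad \Lambda^q=\lim_k\,(\Gamma^q/\Gamma^q_{>k})\otimes D,$$
with limits taken degreewise. The quotient $D/p$ is a graded field. Hence $D_0$ is a complete discrete valuation ring with uniformizer $p$.

**Lemma 2.1.**

*(a) Let $N$ be an abelian group that is torsion-free or killed by a power of $p$. Then $\pi_*Z(N)=N((t))^\wedge_p$, naturally in $N$.*

*(b) Using the complex orientation of the first tensor factor,*
$$\pi_*Z(\mathrm{MU}^{[q]})=\Lambda^q,\qquad \pi_*\widehat\Phi(\mathrm{MU}^{[q]})=\Lambda^q/\big([p](t_1),\dots,[p](t_n)\big).$$
*The last ring is the limit of the rings $\big((\Gamma^q/\Gamma^q_{>k})\otimes D/p^k\big)/([p](t_1),\dots,[p](t_n))$.*

*Proof.* For an $\mathrm{MU}$-module $M$ we have $\pi_*M^{tT}=M_*((t_1))$, and the Gysin sequence gives $M^{tC_p}=M^{tT}/[p](t_1)$. Let $\Psi(M)$ be the $n$-fold iterate of $(-)^{tT}$. Then
$$\pi_*\Psi(M)=M_*((t)),\qquad \Phi(M)=\Psi(M)/([p](t_1),\dots,[p](t_n)).$$

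The natural map $\Psi(M)\to\Phi(M)^{hT^n}$ takes multiplication by $[p](t_i)$ to multiplication by the Euler class of the $i$-th residual circle. The target is complete for these Euler classes, and its quotient by them is $\Phi(M)$. So it is the completion of $\Psi(M)$ at the classes $[p](t_i)$.

For $M=N$ or $M=\tau_{\le k}\mathrm{MU}^{[q]}$, we have $[p](t_i)=pt_i$ modulo nilpotents. The completion is therefore $p$-completion. This proves (a) and the first formula of (b).

For the remaining claims, multiply the polynomial generators of $\Gamma^q$ by powers of $t_1$ to obtain elements $y_1,y_2,\dots$ of degree zero. We include the $v_k$, $k\geq1$, among these generators. Then
$$\Lambda^q=\Lambda^q_0[t_1^{\pm1}],\qquad \Lambda^q_0=\lim_bD_0[[y_1,\dots,y_b]].$$

Each ring in this limit is regular local. All coefficients of the $p$-series lie in $(p,v_1,v_2,\dots)$. Hence, modulo the square of the maximal ideal,
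$$[p](t_i)/t_1\equiv\sum_{k\ge0}\big(v_kt_1^{p^k-1}\big)(t_i/t_1)^{p^k}.$$

The Moore determinant $\det\big((t_i/t_1)^{p^k}\big)_{1\le i\le n,\ 0\le k<n}$ is nonzero in $D_0/p$. For large $b$, the elements $[p](t_i)/t_1$ are therefore part of a regular system of parameters. Their Koszul complex resolves the quotient, which is a complete Noetherian local ring. The transition maps in $b$ are surjective, so passage to the limit proves the remaining claims. ∎

## 3. A Hensel lemma for filtered rings

**Lemma 3.1.** *Let $a$ be a positive multiple of $p-1$, and let $B$ be a filtered ring with $u^a=0$ in $\pi_0B^{-a}$. If $m>pa/(p-1)$, there is a ring map $B/u^m\to B$ whose composite with $B\to B/u$ is homotopic, as a ring map, to the projection.*

*Proof.* We first work in nonpositive weights and write $A_i=A^{-i}$ for $i\ge0$.

**A cell structure on $\mathbf 1/u$.** Put $C(0)=\mathbf 1$. Given $C(i-1)$, let $K_i=C(i-1)_i$ and form the pushout of rings
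$$C(i)=C(i-1)\otimes_{\operatorname{Free}(K_i\langle i\rangle)}\mathbf 1.$$
Here $K_i\langle i\rangle$ is the filtered spectrum freely generated by $K_i$ in index $i$. It maps tautologically to $C(i-1)$ and by zero to $\mathbf 1$.

By induction, $C(i)_0=\mathbb S$ and $C(i)_k=0$ for $0<k\le i$. So $\operatorname{colim}C(i)=\mathbf 1/u$. A ring map $C(i-1)\to B'$ extends over $C(i)$ whenever $K_i\to B'_i$ is null.

We claim that $K_i=0$ unless $i$ is a power of $p$. Apply the associated graded functor, followed by derived $\mathbb E_\infty$-indecomposables. The cell structure shows that the result for $\mathbf 1/u$ is $\Sigma K_i$ in index $i$. On the other hand, the Rees construction identifies
$$\mathrm{gr}(\mathbf 1/u)=\mathbb S\otimes_{\mathbb S[\mathbb N]}\mathbb S.$$
Thus $K_i$ is the index-$i$ part of the indecomposables of the graded monoid ring $\mathbb S[\mathbb N]$.

Indecomposables are computed by stabilizing the reduced iterated bar constructions [BM]. The index-$i$ part of the $k$-fold bar construction of $\mathbb S[\mathbb N]$ is $\Sigma^\infty (S^k)^{\wedge i}/\Sigma_i$. Hence
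$$K_i\simeq \mathrm{SP}^i(\mathbb S)/\mathrm{SP}^{i-1}(\mathbb S).$$
This quotient of symmetric product spectra is $p$-locally zero unless $i$ is a power of $p$ [Na, AD]. This proves the claim.

**Mapping the cells to $B$.** For real $\lambda\ge0$, put $(B_{(\lambda)})_i=B_{\lfloor\lambda i\rfloor}$. The function $i\mapsto\lfloor\lambda i\rfloor$ is monotone and superadditive. So $B_{(\lambda)}$ is a filtered ring, and there are ring maps $B_{(\lambda)}\to B_{(\lambda')}$ for $\lambda\le\lambda'$.

Put $\lambda_{-1}=0$ and $\lambda_k=a(1+p^{-1}+\cdots+p^{-k})$. Suppose we have a ring map $C(p^k-1)\to B_{(\lambda_{k-1})}$; for $k=0$ take the unit. In index $p^k$, the map
$$B_{(\lambda_{k-1})}\to B_{(\lambda_k)}$$
is multiplication by $u^a$, which is null. The composite to $B_{(\lambda_k)}$ therefore extends over $C(p^k)=C(p^{k+1}-1)$.

In the colimit we obtain $\mathbf 1/u\to B_{(m')}$, where $m'=pa/(p-1)$ is an integer. By adjunction this gives a ring map $\mathbf 1/u^{m'}=L_{m'}(\mathbf 1/u)\to B$.

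**Compatibility modulo $u$.** Extend $\mathbf 1/u^m\to\mathbf 1/u^{m'}\to B$ to a $B$-algebra map $B/u^m\to B$. We must compare two $B$-algebra maps $B/u^m\to B/u$. Their restrictions to $\mathbf 1/u^m$ both factor through the ring map
$$\mathbf 1/u^{m'}\otimes\mathbf 1/u\longrightarrow B\otimes\mathbf 1/u.$$
The source is concentrated in weights $0$ and $-m'$. Since $m'<m$, the two restrictions agree by (U). ∎

## 4. Mapping $\mathbb F_p$ to an iterated Tate construction

**Lemma 4.1.** *For $m=(p-1)p^{n-1}$, there is a ring map $\mathbb F_p\to\Phi(\mathbb S/\mathrm{fil}^m\mathbb S)$.*

*Proof.* The filtered Tate diagonal is a lax symmetric monoidal transformation $L_pA\to(A^{\otimes p})^{tC_p}$ [AMMN, Appendix A]. For a filtered ring $A$, composing with multiplication gives a ring map $L_pA\to A^{tC_p}$. Tensor with $L_p(\mathbf 1/u^k)=\mathbf 1/u^{pk}$ and take weight zero. This gives a ring map
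$$A^0/A^k\longrightarrow(A^0/A^{pk})^{tC_p}.\tag{2}$$

There is a ring map $\mathbb F_p\to\mathrm{THH}(\mathbb F_p)\to\mathbb Z_{(p)}^{tC_p}$ by [NS, §IV.4]. Also $\mathbb Z_{(p)}=\mathbb S/\mathrm{fil}^{p-1}\mathbb S$. Now apply (2) for $A=\mathrm{fil}^*\mathbb S$ inside the Tate construction, $n-1$ times. ∎

For the rest of §§4–5, put $s=r+\ell$ and assume $s\ge1$. Let $E=\mathrm{MU}[v_s^{-1}]$, and define
$$e^q=\tau_{\ge0}E^{[q]}\times_{\pi_0E^{[q]}}\mathbb Z_{(p)},\qquad e=\operatorname{Tot}_\ell e^\bullet.$$
There is a cosimplicial ring map $\mathrm{MU}^{[\bullet]}\to e^\bullet$.

**Proposition 4.2.** *If (1) holds, there are ring maps $\mathbb F_p\to\widehat\Phi(e)$ and $X_n(\mathbb F_p)\to Z(e)$.*

*Proof.* Put $b=p^s-1$, $a=(\ell+1)b$ and $m=(p-1)p^{n-1}$. Inequality (1) says exactly that $m>pa/(p-1)$.

Consider the filtered rings
$$A^w=\operatorname{Tot}_\ell\tau_{\ge2w}E^{[\bullet]},\qquad B=\lim_k\Phi(A)/u^k.$$
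Then $B$ is complete, $(B/u^k)^0=\Phi(A^0/A^k)$, and $B^0=\widehat\Phi(A^0)$. Since $e=A^0\times_{A^0/A^1}\mathbb Z_{(p)}$, we have
$$\widehat\Phi(e)=B^0\times_{(B/u)^0}\Phi(\mathbb Z_{(p)}).\tag{3}$$
This pullback makes $\widehat\Phi(e)$ a ring with $T^n$-action under $\widehat\Phi(\mathbb S)$.

First we show that $u^a=0$ in $\mathbb F_p\otimes A$. In the filtered ring $\tau_{\ge2*}E$, the class $u^b$ is the product of
$$v_s\in\pi_{2b}\tau_{\ge0}E\qquad\text{and}\qquad v_s^{-1}\in\pi_{-2b}\tau_{\ge-2b}E.$$
The first factor has zero mod $p$ Hurewicz image, already in $\mathrm{MU}$. So $u^b$ annihilates the homotopy groups of $\mathbb F_p\otimes\tau_{\ge2*}E^{[q]}$ for every $q$. The tower for $\operatorname{Tot}_\ell$ has $\ell+1$ layers, each a shifted retract of one of these objects. Hence $u^a=0$ in $\mathbb F_p\otimes A$.

Lemma 4.1 and the map $\mathrm{fil}^*\mathbb S\to A$ give a ring map
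$$f\colon\mathbb F_p\to\Phi(\mathbb S/\mathrm{fil}^m\mathbb S)\to(B/u^m)^0.$$
Together with $A\to B$, this makes $B/u^m$ an algebra over $\mathbb F_p\otimes A$. Thus $u^a$ vanishes in $B/u^m$, and so $u^a=u^my$ for some $y\in\pi_0B^{m-a}$.

Multiplication by $1-u^{m-a}y$ is an equivalence on $B/u$. By completeness it is an equivalence on $B$. It follows that $u^a=0$ in $B$.

Now compose $f$ with the map $(B/u^m)^0\to B^0$ of Lemma 3.1. The further composite to $(B/u)^0$ agrees with the reduction of $f$. That reduction factors through $\Phi(\mathbb S/\mathrm{fil}^1\mathbb S)=\Phi(\mathbb Z_{(p)})$. By (3), we obtain a ring map $\mathbb F_p\to\widehat\Phi(e)$.

Finally, $T^n\otimes-$ is left adjoint to the functor that forgets a $T^n$-action on a ring. So this map extends to an equivariant ring map $T^n\otimes\mathbb F_p\to\widehat\Phi(e)$. Take homotopy fixed points. ∎

## 5. A chromatic comparison

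Define a cosimplicial spectrum
$$M^\bullet=\begin{cases}e^\bullet,&r=0,\\ \tau_{\ge0}(V\otimes E^{[\bullet]}),&r\ge1.\end{cases}$$
There are maps $V\otimes \mathrm{MU}^{[\bullet]}\to V\otimes e^\bullet\to M^\bullet$. Put
$$P^\bullet=Z(V\otimes \mathrm{MU}^{[\bullet]}),\qquad P'^\bullet=Z(M^\bullet).$$

**Proposition 5.1.** *The spectra $P^q$ and $P'^q$ are even. For every $k$, the homotopy fibre of the map of cochain complexes $\pi_{2k}P^\bullet\to\pi_{2k}P'^\bullet$ has $H^i=0$ for $i\le\ell$.*

*Proof.* For an $\mathrm{MU}_*\mathrm{MU}$-comodule $N$, let $\mathcal K(N)$ be the homotopy fibre of the map from its cobar complex to the $E_*E$-cobar complex of $E_*\otimes_{\mathrm{MU}_*}N$. This functor takes short exact sequences to fibre sequences.

The theory $E$ is Landweber exact of height $s$. The change-of-rings theorem [HSa, Theorem 3.1; HSt] therefore says that $\mathcal K(N)$ is acyclic if, for some $i\le s$, the comodule $N$ is $(v_0,\dots,v_{i-1})$-power torsion and $v_i$ acts invertibly on it.

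Start with $N_r=\mathrm{MU}_*V$ and form the chromatic sequences
$$0\to N_i\to v_i^{-1}N_i\to N_{i+1}\to0\qquad(r\le i\le s).$$
There are $\ell+1$ of them, and $E_*\otimes_{\mathrm{MU}_*} N_{s+1}=0$. Hence, in internal degree $d$,
$$H^i\mathcal K(N_r)_d\cong\operatorname{Ext}^{i-\ell-1,\,d}_{\mathrm{MU}_*\mathrm{MU}}(\mathrm{MU}_*,N_{s+1}).\tag{4}$$

For $d\ge0$, let $C_d$ be the homotopy fibre of $\pi_d(V\otimes \mathrm{MU}^{[\bullet]})\to\pi_dM^\bullet$. We claim that
$$H^iC_d=0\ \text{ for }i\le\ell,\qquad H^{\ell+1}C_d\text{ is killed by a power of }p.\tag{5}$$

If $d$ is odd, or if $r=d=0$, the complex is acyclic. Otherwise $C_d=\mathcal K(N_r)_d$, and (4) gives the vanishing. The torsion bound is immediate when $r\ge1$.

When $r=0$ and $d>0$, use the Adams operation $\psi^{1+p}$. It acts naturally and semilinearly on comodules, and it fixes primitives. On $\mathrm{MU}_d$ it is multiplication by $(1+p)^{d/2}$. This formula passes to localizations and quotients, hence to $N_{s+1}$. So the primitives of degree $d$ in $N_{s+1}$ are killed by the nonzero integer $(1+p)^{d/2}-1$. This proves (5).

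The spectra $V\otimes \mathrm{MU}^{[q]}$ and $M^q$ are connective and even. Their homotopy groups are torsion-free if $r=0$, and are killed by a power of $p$ if $r\geq1$. By Lemma 2.1(a), $Z$ takes their Postnikov layers to even spectra. Thus $P^q$ and $P'^q$ are even.

It also follows that the fibre complex in the proposition is the limit of a tower of surjections. The successive kernels are homogeneous components of the derived completions $C_d((t))^\wedge_p$, for $d\ge0$.

Property (5) passes to $C_d((t))$ by exactness. For any complex $C$ there is an exact sequence
$$0\to\operatorname{Ext}(\mathbb Z/p^\infty,H^iC)\to H^i(C^\wedge_p)\to\operatorname{Hom}(\mathbb Z/p^\infty,H^{i+1}C)\to0.$$
So the kernels have no cohomology in degrees $\le\ell$. The Milnor sequence gives the same conclusion for the limit. ∎

## 6. A filtered splitting

Put $Q^\bullet=\widehat\Phi(\mathrm{MU}^{[\bullet]})$. By Lemma 2.1, this is a cosimplicial even ring.

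**Proposition 6.1.** *There is a map of $\mathrm{fil}^*\mathbb S$-modules $\mathrm{fil}^*Q\to(\mathrm{fil}^*\mathbb S)^\wedge_p$ whose composite with the unit is the completion map.*

We first describe $\pi_*Q^\bullet$ as the functions on a groupoid of formal group laws.

### Three groupoids

A *test ring* is an evenly graded commutative ring $R$ in which $p$ is nilpotent. In this section all maps, polynomials and formal group laws are homogeneous, with variables of degree $-2$. The symbol $\equiv$ means congruence modulo nilpotents.

Call a formal group law $F$ *small* if it is a polynomial and $F\equiv x+y$. Call a strict isomorphism $g$ *small* if it is a polynomial and $g\equiv x$. Let $\mathcal M(R)$ be the groupoid of small laws and small strict isomorphisms.

By Quillen's theorem, the $q$-simplices of its nerve are the ring maps $\Gamma^q\to R$ that vanish in all sufficiently high degrees. In particular, a small law has polynomial inverse series and makes $\mathbb A^1_R$ a group scheme.

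For a ring map $\delta\colon D\to R$ and nilpotent elements $\epsilon_1,\dots,\epsilon_n\in R_{-2}$, Taylor's formula defines another ring map
$$(\delta+\epsilon)(f)=\sum_\mu\delta(\partial^{[\mu]}f)\,\epsilon^\mu.$$
Here the $\partial^{[\mu]}$ are divided partial derivatives. Write $\delta\sim\delta+\epsilon$. This is an equivalence relation, which we regard as a groupoid $\mathcal D(R)$.

Finally, let $\mathcal Q(R)$ be the following groupoid.

* An object is a pair $(F,\delta)$, with $F$ small and $[p]_F(\delta t_i)=0$ for all $i$.
* Morphisms $(F,\delta)\to(F',\delta')$ exist only if $\delta\sim\delta'$. They are the small strict isomorphisms $g\colon F\to F'$ with $g(\delta t_i)=\delta't_i$ for all $i$.

For a functor $\mathcal G$ from test rings to groupoids, let $C^q(\mathcal G;w)$ be the group of natural maps from the $q$-simplices of the nerve of $\mathcal G(R)$ to $R_{2w}$. An isomorphism of functors between such groupoids, natural in $R$, induces a cochain homotopy.

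Lemma 2.1(b) and the Yoneda lemma give
$$\pi_{2w}Q^\bullet=C^\bullet(\mathcal Q;w).\tag{6}$$
To check the cosimplicial structure, note that a change of complex orientation by $g$ acts on Laurent series by $t_i\mapsto g(t_i)$. Over $\Gamma^q/\Gamma^q_{>k}$, the difference $g(t_i)-t_i$ is nilpotent. So this substitution is the Taylor shift just defined.

**Lemma 6.2.** *There is an equivalence $c\colon\mathcal M\times\mathcal D\to\mathcal Q$ whose quasi-inverse, unit and counit are natural in the test ring. The formal group law underlying $c(G,\delta)$ is naturally strictly isomorphic to $G$.*

The last isomorphism is not required to be small.

*Proof.* Define
$$\wp(x)=x\prod_\omega(1-x/\omega)\in D[x],$$
where $\omega$ runs over the nonzero sums $\sum a_it_i$ with $0\le a_i<p$. These sums are units of $D$. We have $\wp(t_i)=0$ and $\wp'(0)=1$. Modulo $p$, the polynomial $\wp$ is additive with derivative $1$.

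Its image $\wp_\delta\in R[x]$ therefore defines a surjective étale map $\mathbb A^1_R\to\mathbb A^1_R$. Given a polynomial $h$ over $R$, any polynomial solution of $\wp_\delta(g)\equiv h$ lifts uniquely to an exact solution. In particular, congruent roots of $\wp_\delta$ are equal.

**The functor.** Given $(G,\delta)$, let $F\equiv x+y$ be the unique polynomial with
$$\wp_\delta(F(x,y))=G(\wp_\delta(x),\wp_\delta(y)).$$
Uniqueness gives $F(0,0)=0$. Since $\wp_\delta$ is invertible as a power series, $F$ is a formal group law and $\wp_\delta\colon F\to G$ is a strict isomorphism. The element $[p]_F(\delta t_i)$ is a nilpotent root of $\wp_\delta$, so it is zero. Put $c(G,\delta)=(F,\delta)$.

Given a small $h\colon G\to G'$ and $\delta\sim\delta'$, let $g\equiv x$ be the unique solution of
$$\wp_{\delta'}\circ g=h\circ\wp_\delta.$$
It is a small strict isomorphism. Also $g(\delta t_i)=\delta't_i$, because these are congruent roots of $\wp_{\delta'}$. This defines $c$ on morphisms. The functor is faithful, since $g$ determines $h$.

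**Quotients.** For $(F,\delta)\in\mathcal Q(R)$, the group $U=(\mathbb Z/p)^n$ acts on $\mathbb A^1_R$ by $F$-translation by the points $\delta t_i$.

Any $U$-invariant polynomial $\nu\equiv\wp_\delta$ defines a $U$-torsor $\mathbb A^1\to\mathbb A^1$. Indeed, $\nu$ is étale and surjective. The map $U\times\mathbb A^1\to\mathbb A^1\times_{\mathbb A^1}\mathbb A^1$ is a map of étale $\mathbb A^1$-schemes that is an isomorphism modulo nilpotents, so it is an isomorphism. Consequently,
$$R[x]^U=R[\nu(x)],\qquad R[x,y]^{U\times U}=R[\nu(x),\nu(y)].\tag{7}$$

**Fullness.** For the object $c(G,\delta)$, the polynomial $\wp_\delta$ is itself $U$-invariant. A morphism $g\colon c(G,\delta)\to c(G',\delta')$ is $U$-equivariant. By (7), we can write $\wp_{\delta'}\circ g=h\circ\wp_\delta$ for a polynomial $h$. Then $h\equiv x$, and $h$ is a strict isomorphism $G\to G'$. Thus $c$ is full.

**Essential surjectivity.** Given $(F,\delta)$, put
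$$\nu(x)=x\prod_{0\ne\omega\in U}\frac{x+_F\omega}{\omega},$$
where $U$ is identified with the orbit of $0$. This polynomial is invariant, $\nu\equiv\wp_\delta$, and $\nu'(0)=1$. By (7), we have $\nu(F(x,y))=G(\nu(x),\nu(y))$ for a unique polynomial $G$. It is a small formal group law.

The unique $g\equiv x$ with $\wp_\delta\circ g=\nu$ fixes each $\delta t_i$. So it is an isomorphism $(F,\delta)\to c(G,\delta)$. All these constructions are natural in $R$, which gives the required quasi-inverse. ∎

Put $\Delta^\bullet_w=C^\bullet(\mathcal D;w)$.

**Lemma 6.3.** *The complex $\Delta_w^\bullet$ is acyclic for $w\ne0$.*

*Proof.* Let $\Theta=\mathbb Z[\lambda]/(\lambda-1)^{|w|+1}$, placed in degree zero. Restrict to test rings that are $\Theta$-algebras. This replaces $\Delta_w^\bullet$ by $\Delta_w^\bullet\otimes\Theta$.

Such a ring has an automorphism $\theta$ given by multiplication by $\lambda^{-k}$ in degree $2k$. By homogeneity, Taylor's formula gives
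$$\theta\circ\delta=\delta+\big((\lambda-1)\delta t_i\big)_i.$$
Thus the endofunctor of $\mathcal D$ induced by $\theta$ is naturally isomorphic to the identity. By naturality of cochains, it acts on $\Delta_w^\bullet\otimes\Theta$ by $\lambda^{-w}$.

It follows that $\lambda^{|w|}-1$ annihilates $H^*(\Delta_w^\bullet)\otimes\Theta$. In the basis of powers of $\lambda-1$, this element has top coefficient $1$. Hence $H^*(\Delta_w^\bullet)=0$. ∎

*Proof of Proposition 6.1.* The groups $\Gamma^q_{2d}$ are finite free $\mathbb Z_{(p)}$-modules. By (6) and the two lemmas, there are quasi-isomorphisms
$$\pi_{2w}Q^\bullet\xrightarrow{\ c^*\ }\prod_{d\ge0}\Gamma^\bullet_{2d}\otimes\Delta^\bullet_{w-d}\longrightarrow\Gamma^\bullet_{2w}\otimes\Delta^\bullet_0.\tag{8}$$

The unit $\Gamma^\bullet\to\pi_*Q^\bullet$ is induced by $(F,\delta)\mapsto F$, regarded as a functor to the groupoid of all formal group laws and strict isomorphisms. By Lemma 6.2, its composite with $c$ is isomorphic to $(G,\delta)\mapsto G$.

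Hence, up to cochain homotopy, (8) identifies the multiplication map
$$\Gamma^\bullet_{2w}\otimes\pi_0Q^\bullet\longrightarrow\pi_{2w}Q^\bullet$$
with the identity of $\Gamma^\bullet_{2w}\otimes\Delta^\bullet_0$. Put $K=\mathrm{gr}^0Q$. By the Eilenberg–Zilber theorem, multiplication is an equivalence of $\mathrm{gr}^*\mathbb S$-modules
$$\mathrm{gr}^*\mathbb S\otimes_{\mathbb Z_{(p)}}K\simeq\mathrm{gr}^*Q.\tag{9}$$

Filter the spectrum of module maps $\mathrm{fil}^*Q\to(\mathrm{fil}^*\mathbb S)^\wedge_p$ by the spectra of maps to $(\mathrm{fil}^{*+w}\mathbb S)^\wedge_p$, for $w\ge0$. This filtration is complete. By (9), its graded pieces are
$$\operatorname{map}_{\mathbb Z_{(p)}}\big(K,(\mathrm{gr}^w\mathbb S)^\wedge_p\big).$$

The homotopy groups of $K$ lie in degrees $\le0$. For $w\ge1$ the target is $1$-connective. Since $\mathbb Z_{(p)}$ has global dimension one, the graded pieces with $w\ge1$ are connective. Therefore every $\mathbb Z_{(p)}$-linear map $K\to\mathbb Z_p$ lifts to a filtered module map.

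The complex $K$ is a sum of shifts of its cohomology groups, and $\pi_0K=H^0(\Delta_0^\bullet)\subset D_0$. Taking the constant term of a Laurent series thus gives a map $K\to\mathbb Z_p$ sending $1$ to $1$.

Choose a lift. Its composite with the unit is determined by an element of $\pi_0(\mathrm{fil}^0\mathbb S)^\wedge_p=\pi_0(\mathrm{gr}^0\mathbb S)^\wedge_p=\mathbb Z_p$. That element is $1$, as required. ∎

## 7. Proofs of the main results

### Proof of Theorem A

**Reduction to $\mathbb F_p$.** Choose a ring map $R\to\pi_0R\to k$, where $k$ is a perfect field of characteristic $p$. The spherical Witt vectors $\mathbb W(k)$ form a connective $p$-complete ring with $\mathbb F_p\otimes\mathbb W(k)\simeq k$ [BSY, §2.1].

Lift an $\mathbb F_p$-basis of $k$ containing $1$. This identifies $\mathbb W(k)$ with a $p$-completed sum of spheres, and gives a unit-preserving map of spectra $\mathbb W(k)\to\mathbb S^\wedge_p$. We obtain equivariant, unit-preserving maps
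$$T^n\otimes R\to T^n\otimes k\to(T^n\otimes\mathbb F_p)\otimes\mathbb W(k)\to T^n\otimes\mathbb F_p.$$
The middle map comes from the universal property of $T^n\otimes k$. So it suffices to treat $R=\mathbb F_p$.

If $r=\ell=0$, the assertion is injectivity on $\pi_0\mathbb S$. Projection to a circle factor gives a ring map $X_n(\mathbb F_p)\to X_1(\mathbb F_p)$, and $\pi_0X_1(\mathbb F_p)=\mathbb Z_p$ [NS, §IV.4]. We may therefore assume $s=r+\ell\ge1$.

Let $\alpha\in\pi_dV$ vanish in $V\otimes X_n(\mathbb F_p)$. Let $w$ be the least integer with $2w>d+\ell$.

**Step 1: $\alpha$ vanishes in $\operatorname{Tot}\tau_{<2w}P'^\bullet$.** By Proposition 4.2 and exactness of $Z$, the class $\alpha$ vanishes in
$$V\otimes Z(e)=\operatorname{Tot}_\ell Z(V\otimes e^\bullet).$$
It therefore vanishes in $\operatorname{Tot}_\ell\tau_{<2w}P'^\bullet$. Since $P'^\bullet$ is even, the fibre of
$$\operatorname{Tot}\tau_{<2w}P'^\bullet\to\operatorname{Tot}_\ell\tau_{<2w}P'^\bullet$$
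has homotopy only in degrees at most $(2w-2)-(\ell+1)\le d-1$. So this map is injective on $\pi_d$.

**Step 2: $\alpha$ vanishes in $\operatorname{Tot}\tau_{<2w}P^\bullet$.** Consider the fibre of
$$\operatorname{Tot}\tau_{<2w}P^\bullet\to\operatorname{Tot}\tau_{<2w}P'^\bullet.$$
Its group $\pi_d$ has a finite filtration by subquotients of the groups
$$H^{2k-d}\operatorname{fib}(\pi_{2k}P^\bullet\to\pi_{2k}P'^\bullet),\qquad d\le2k<2w.$$
Here $2k-d\le\ell$, so these groups vanish by Proposition 5.1. Thus this map is also injective on $\pi_d$.

**Step 3: $\alpha$ vanishes in $V/\mathrm{fil}^wV$.** Tensor any of the cofibre sequences defining $V$ with $\mathrm{MU}^{[q]}$ or with $Z(\mathrm{MU}^{[q]})$. All three terms are even, as in the proof of Proposition 5.1. The sequence therefore remains a cofibre sequence after applying $\tau_{\ge2k}$, for every $k$.

By induction on $r$, the module $\mathrm{fil}^*V$ is built from finitely many shifts of $\mathrm{fil}^*\mathbb S$, and
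$$\mathrm{fil}^*P\simeq\mathrm{fil}^*V\otimes_{\mathrm{fil}^*\mathbb S}\mathrm{fil}^*Z(\mathrm{MU}^{[\bullet]}).$$

Forgetting fixed points gives a ring map $Z(\mathrm{MU}^{[\bullet]})\to Q^\bullet$. Composing with Proposition 6.1 yields a map $\mathrm{fil}^*P\to(\mathrm{fil}^*V)^\wedge_p$ that extends the completion map of $\mathrm{fil}^*V$.

By Step 2, $\alpha$ vanishes in $(V/\mathrm{fil}^wV)^\wedge_p$. The homotopy groups of $V/\mathrm{fil}^wV$ are finitely generated over $\mathbb Z_{(p)}$, so it already vanishes before completion.

**Conclusion.** The class $\alpha$ lifts to $\mathrm{fil}^wV$. Its image in $\operatorname{Tot}_\ell(V\otimes \mathrm{MU}^{[\bullet]})$ therefore comes from $\operatorname{Tot}_\ell\tau_{\ge2w}(V\otimes \mathrm{MU}^{[\bullet]})$. This spectrum is $(2w-\ell)$-connective, and $2w-\ell>d$. So the image is zero, and $\alpha$ has Adams–Novikov filtration greater than $\ell$. ∎

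### Proof of Corollaries B and C

A ring map $R'\to X_b(R)$ gives a ring map $R'\to(T^{a+b}\otimes R)^{hT^b}$. The target has a $T^a$-action. By the universal property, we obtain a ring map
$$X_a(R')\to X_{a+b}(R).\tag{10}$$
Together with the multiplicative trace [BGT], this gives $K^{(a)}(R)\to X_a(R)$ by induction.

There is a $T$-equivariant ring map $\mathbb Z\to\mathrm{THH}(\mathbb F_p)$, with trivial action on the source [NS, §IV.4]. By (10), we get ring maps
$$K^{(n-1)}(\mathbb Z)\to X_{n-1}(\mathbb Z)\to X_n(\mathbb F_p).$$

For odd $p$, Devalapurkar and Raksit [DR] prove that $\mathrm{THH}(\mathbb Z)^\wedge_p\simeq\tau_{\ge0}(j_p^{tC_p})$ as rings with $T$-action. This gives a ring map $j_p\to X_1(\mathbb Z)^\wedge_p\to X_2(\mathbb F_p)$.

Quillen's calculation [Qu] gives $L_{K(1)}K(\mathbb F)\simeq L_{K(1)}\mathbb S$, and hence a ring map $K(\mathbb F)\to j_p$. So we also have ring maps
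$$K^{(n-1)}(\mathbb F)\to X_{n-2}(j_p)\to X_n(\mathbb F_p).$$

Every ring in Corollary B thus maps to a ring covered by Theorem A, which proves that corollary.

Corollary C is the case $V=\mathbb S$ and $n=\ell+1$. Its last two assertions use that the indicated $\beta$- and $\gamma$-elements are nonzero on the $2$- and $3$-lines of the Adams–Novikov spectral sequence [MRW]. By sparseness, these lines receive no differentials at the primes in question. ∎
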